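# The Calderón problem with local data for bounded and unbounded potentials in dimensions $n\ge3$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that Cauchy data on an arbitrary nonempty open subset of the boundary of a bounded Lipschitz domain in $\mathbb R^n$, $n\ge3$, determine a complex potential in the whole domain. The potential may be any bounded measurable function, or any function in $L^p$ with $p>\max\{n/2,n-2\}$. The result holds for both the local Dirichlet-to-Neumann and the local Neumann-to-Dirichlet map. We also recover $W^{2,p}$ conductivities, and an unknown obstacle together with the potential around it.

## 1. Introduction

Throughout, $n\ge3$, domains are connected, potentials are complex valued, and
$$\max\{n/2,\,n-2\}<p<\infty .$$
Bounded potentials are therefore included. For $n=3,4$ the condition is just $p>n/2$.

Let $\Omega$ be a bounded Lipschitz domain, let $\Gamma\subset\partial\Omega$ be nonempty and open, and let $q\in L^p(\Omega)$. With $u$ ranging over the $H^1(\Omega)$ solutions of $(-\Delta+q)u=0$, put
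$$\mathcal C^D_\Gamma(q)=\{(u|_\Gamma,\partial_\nu u|_\Gamma):\operatorname{supp}(u|_{\partial\Omega})\subset\Gamma\},$$
$$\mathcal C^N_\Gamma(q)=\{(u|_\Gamma,\partial_\nu u|_\Gamma):\operatorname{supp}(\partial_\nu u)\subset\Gamma\}.$$
When the Dirichlet-to-Neumann or Neumann-to-Dirichlet map exists, the corresponding set is its graph, with both inputs and observations restricted to $\Gamma$. The *local data problem* asks whether these data determine $q$. For $q\in L^\infty$ it is the local case of Question 2 in the survey of Kenig and Salo [KS2].

### Previous results

Uniqueness with full data goes back to Sylvester and Uhlmann [SU]. The main partial data results are the following.

- Bukhgeim–Uhlmann [BU] and Kenig–Sjöstrand–Uhlmann [KSU] proved uniqueness for input and observation sets which together cover the boundary. Chung [Ch] proved the Neumann-to-Dirichlet analogue. Results of this type hold for $L^{n/2}$ potentials (Chung–Tzou [CT]) and for conductivities with about $3/2$ derivatives (Krupchyk–Uhlmann [KU]).
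- Local data suffice if the inaccessible boundary is flat or spherical (Isakov [I]; see Kenig–Salo [KS1] for other special shapes), or if the potential is known near the whole boundary (Ammari–Uhlmann [AU]).
- Arbitrary $\Gamma$ was treated in dimension two by Imanuvilov–Uhlmann–Yamamoto [IUY], and for the linearization at $q=0$ by Dos Santos Ferreira–Kenig–Sjöstrand–Uhlmann [DKSU].

There are also several results from 2026. In dimension three, [P1] recovers the potential near a boundary point from local data, for potentials supported away from $\Gamma$. The paper [P2] recovers smooth real potentials on compact Riemannian manifolds from full data. I also understand that an OpenAI preprint announces uniqueness for $C^\infty$ metrics from one boundary patch. I have not been able to consult it, and I claim no priority for smooth coefficients. Finally, [P3] recovers an obstacle and a surrounding potential simultaneously in dimension two, a question that earlier papers had left open.

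### New results

**Theorem 1.** Let $q_1,q_2\in L^p(\Omega)$. If $\mathcal C^D_\Gamma(q_1)=\mathcal C^D_\Gamma(q_2)$, or if $\mathcal C^N_\Gamma(q_1)=\mathcal C^N_\Gamma(q_2)$, then $q_1=q_2$ in $\Omega$.

No geometric condition is imposed on $\Gamma$ or its complement. The potentials need not be continuous, small, or known near any part of the boundary.

**Corollary 2.** Let $O_1,O_2\Subset\Omega$ be Lipschitz open sets, possibly empty, such that $\Omega_j=\Omega\setminus\overline{O_j}$ is connected. Let $q_j\in L^p(\Omega_j)$. If the sets $\mathcal C^D_\Gamma(q_j)$, formed in $\Omega_j$, agree, then $O_1=O_2$ and $q_1=q_2$.

**Corollary 3.** Let $\partial\Omega$ be $C^2$ and let $a_1,a_2\in W^{2,p}(\Omega)$ be positive on $\overline\Omega$. If the Dirichlet-to-Neumann maps of $\operatorname{div}(a_j\nabla\,\cdot)$ agree on $\Gamma$ for all inputs supported in $\Gamma$, then $a_1=a_2$.

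These follow from an interior theorem. Let $D\subset\mathbb R^n$ be a domain and let $L=-\Delta+q$ with $q\in L^p_{\rm loc}(D)$. A *Green operator* for $L$ is a continuous linear map $G:H^{-1}_{\rm comp}(D)\to H^1_{\rm loc}(D)$ such that
$$LG\varphi=\varphi,\qquad \langle\varphi,G\psi\rangle=\langle\psi,G\varphi\rangle .$$
All pairings and dot products in this paper are bilinear. Symmetry implies $GLu=u$ for $u\in H^1_{\rm comp}(D)$.

**Theorem 4.** Let $G_j$ be Green operators for $L_j=-\Delta+q_j$ on $D$, and let $U\subset D$ be nonempty and open. If $G_1\varphi=G_2\varphi$ on $U$ for all $\varphi\in H^{-1}_{\rm comp}(U)$, then $q_1=q_2$ and $G_1=G_2$ on $D$.

We do not treat the remaining exponents $p\ge n/2$, general Lipschitz conductivities, or disjoint input and observation sets.

### Method

Our first step resembles the device behind Chung's Carleman estimate [Ch]. One factors the conjugated Laplacian into two first-order operators and treats low and high tangential frequencies separately, because one factor reverses its direction of stable integration.

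Here the splitting is sharp. It then produces Faddeev's Green function [F], whose derivative with respect to the Carleman weight is carried by the sphere where the reversal occurs. This gives the $\bar\partial$-equation of Nachman–Ablowitz, Beals–Coifman and Henkin–Novikov [NA, BC, HN], which couples only solutions with the same exponential growth.

The main new step is a Carleman estimate for that equation in the space of *pairs of complex frequencies* (Proposition 8). It rests on the usual weighted $\bar\partial$ commutator identity [H], and it yields a support theorem. The use of a Kelvin transform and of propagation by balls follows [DKSU]. Comparing Green functions on an enlarged domain is standard; see [LU].

Besides standard elliptic regularity, we use three published results.

- **Unique continuation** [JK]. If $q\in L^{n/2}_{\rm loc}$, an $H^1_{\rm loc}$ solution of $(-\Delta+q)u=0$ on a domain which vanishes on a nonempty open set vanishes identically.
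- **Stein–Tomas** [St]. For $d\ge2$, Fourier extension is bounded from $L^2(S^{d-1})$ to $L^{2(d+1)/(d-1)}(\mathbb R^d)$.
- **Boundary determination** [Br], for Corollary 3 only. The local Dirichlet-to-Neumann map on $\Gamma$ determines the values on $\Gamma$ of a positive conductivity in $C(\overline\Omega)$.

## 2. Factorization and exponentially growing solutions

Put $B=\{|x|<4\}$ and fix
$$m=\frac{2p}{p-1},\qquad b=\frac{n-2}{p}\in(0,1),\qquad 0<\vartheta<1-\frac n{2p}.$$
Then $2<m<2n/(n-2)$, and multiplication by an $L^p$ function maps $L^m$ to $L^{m'}$. Let
$$V=\{\rho\in\mathbb C^n\setminus\{0\}:\rho\cdot\rho=0\}.$$
A vector $\rho=\alpha+i\gamma$ lies in $V$ exactly when $\alpha\ne0$ and $\gamma$ lies on the sphere
$$S_\alpha=\{\gamma\in\mathbb R^n:\gamma\perp\alpha,\ |\gamma|=|\alpha|\}.$$

Let $S$ be the sphere of radius $t>0$ about the origin in a hyperplane $\Pi\ni0$, and put $\mathcal E_t\psi(x)=\int_Se^{i\eta\cdot x}\psi(\eta)\,dS$. Then
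$$\|\mathcal E_t\psi\|_{L^m(B\cap\Pi)}+\|\mathcal E_t\psi\|_{L^m(B)}\le Ct^{b/4}\|\psi\|_{L^2(S)}.\tag{1}$$
Indeed, the norm into $L^2(B\cap\Pi)$ is bounded uniformly in $t$. To see this, insert a smooth cutoff in $x$ and apply Schur's test, using that $S$ meets each unit ball in a set of bounded measure. By Stein–Tomas and scaling, the norm into $L^{2n/(n-2)}(\Pi)$ is $Ct^{(n-2)/(2n)}$. Hölder's inequality with weight $n/(2p)$ on the second bound gives (1) on $B\cap\Pi$. The bound on $B$ follows because $\mathcal E_t\psi$ is constant in the normal direction.

Fix $\alpha\ne0$, put $a=|\alpha|$, and write $x=x^\perp+y\alpha/a$. Take the Fourier transform in $x^\perp$, with dual variable $\eta$ and $t=|\eta|$. The operator $e^{-\alpha\cdot x}(-\Delta)e^{\alpha\cdot x}$ becomes
$$-(\partial_y+a+t)(\partial_y+a-t).$$
Invert the first factor by integrating from $-\infty$. Invert the second from $-\infty$ if $t<a$, and from $+\infty$ if $t>a$. The resulting kernel is
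$$K_a(t,y)=e^{-ay}\,\frac{e^{-t|y|}-1_{\{t<a\}}e^{ty}}{2t},\qquad |K_a(t,y)|\le\frac{e^{-|t-a||y|}}{2t}.\tag{2}$$
It is the partial Fourier transform of $e^{-\alpha\cdot x}E_\alpha$, where $E_\alpha=E_0-H_\alpha$, $E_0$ is the Newton kernel, and
$$H_\alpha(x)=c_n\int_{\eta\perp\alpha,\ |\eta|<a}e^{(|\eta|\alpha/a+i\eta)\cdot x}\frac{d\eta}{|\eta|},\qquad c_n=\tfrac12(2\pi)^{1-n}.$$
The function $H_\alpha$ is harmonic in $x$. Rotating and rescaling the domain of integration shows that it is smooth in $(\alpha,x)$ for $\alpha\ne0$. Let $\mathcal K_\alpha$ denote convolution with $e^{-\alpha\cdot x}E_\alpha$.

**Lemma 5.** We have $\|\mathcal K_\alpha\|_{L^{m'}(B)\to L^m(B)}\le C(1+|\alpha|)^{-\vartheta}$. Moreover, with $\rho'=\alpha+i\gamma'$,
$$\nabla_\alpha H_\alpha(x)=\frac{c_n}{|\alpha|^2}\int_{S_\alpha}\overline{\rho'}\,e^{\rho'\cdot x}\,dS(\gamma').\tag{3}$$

*Proof.* For fixed $y$, the Fourier multiplier $K_a(|\eta|,y)$ equals $(2\pi)^{1-n}\int_0^\infty K_a(t,y)\mathcal E_t\mathcal E_t^*\,dt$. Put $\beta=b/2+\vartheta$, so $\beta<1-1/p$. By (1) and (2), for $0<|y|\le8$ its $L^{m'}\to L^m$ norm on $B\cap\alpha^\perp$ is at most
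$$C\int_0^\infty t^{b/2-1}e^{-|t-a||y|}\,dt\le C(1+a)^{-\vartheta}|y|^{-\beta}.$$
For $a\ge1$ this follows from $e^{-|t-a||y|}\le C(|t-a||y|)^{-\beta}$. For $a\le1$ use $e^{-|t-a||y|}\le e^8e^{-t|y|}$. Since $|y|^{-\beta}\in L^{p'}(-8,8)$, Young's inequality in $y$ proves the norm bound.

For (3), take $\alpha=ae_n$. The radial derivative is $c_na^{-1}\int_{S_\alpha}e^{\rho'\cdot x}dS$, as claimed. When $e_n$ is rotated towards $e_l$, $l<n$, the derivative of $h=e^{|\eta|x_n+i\eta\cdot x}$ is
$$(|\eta|x_l-i\eta_lx_n)h=-i|\eta|\,\partial_{\eta_l}h .$$
The divergence theorem gives $a\,\partial_{\alpha_l}H_\alpha=-ic_n\int_{S_\alpha}(\gamma'_l/a)e^{\rho'\cdot x}dS$. ∎

Let $Q\in L^p(B)$ have small norm, the threshold depending only on $n,p$. For every $\rho=\alpha+i\gamma\in V$ define
$$u_\rho=e^{\alpha\cdot x}(I+\mathcal K_\alpha Q)^{-1}e^{i\gamma\cdot x}.$$
This is the unique solution in $L^m(B)$ of
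$$u_\rho+E_\alpha*(Qu_\rho)=e^{\rho\cdot x}.\tag{4}$$
It depends smoothly on $\rho$ and solves $(-\Delta+Q)u_\rho=0$ in $B$. Hence it lies in $W^{2,m'}_{\rm loc}(B)\subset H^1_{\rm loc}(B)$. By Lemma 5,
$$\|e^{-\rho\cdot x}u_\rho-1\|_{L^m(B)}\le C(1+|\alpha|)^{-\vartheta}.\tag{5}$$

For $\rho'=\alpha+i\gamma'$ with $\gamma'\in S_\alpha$, put $\mathbf t(\rho,\rho')=\int_Be^{-\rho'\cdot x}Qu_\rho\,dx$. Let $T_\alpha$ be the integral operator on $L^2(S_\alpha)$ with this kernel. For a complex tangent vector $v$, write $\bar\partial_v=\sum\bar v_l\,\partial/\partial\bar\rho_l$.

**Lemma 6.** We have $\|T_\alpha\|\le C\|Q\|_p|\alpha|^{b/2}$. If $v\cdot\rho=0$, then
$$\bar\partial_vu_\rho=\frac{c_n}{2|\alpha|^2}\int_{S_\alpha}\overline{v\cdot(\rho'-\rho)}\;\mathbf t(\rho,\rho')\,u_{\rho'}\,dS(\gamma').\tag{6}$$

*Proof.* The bound follows from (1) and the identity
$$\int_{S_\alpha}\psi_1\,T_\alpha\psi_2\,dS=\int_B(\mathcal E_a\psi_2)(-x)\,Q(x)\,\big[(I+\mathcal K_\alpha Q)^{-1}\mathcal E_a\psi_1\big](x)\,dx .$$
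On functions of $\alpha$, the operator $\bar\partial_v$ acts as $\frac12\bar v\cdot\nabla_\alpha$. Differentiating (4) and using (3) gives
$$\bar\partial_vu_\rho+E_\alpha*(Q\,\bar\partial_vu_\rho)=\frac{c_n}{2|\alpha|^2}\int_{S_\alpha}\overline{v\cdot\rho'}\;\mathbf t(\rho,\rho')\,e^{\rho'\cdot x}\,dS .$$
The operator on the left depends only on $\alpha$, so its inverse sends $e^{\rho'\cdot x}$ to $u_{\rho'}$. Finally, $v\cdot\rho'=v\cdot(\rho'-\rho)$. ∎

## 3. A differential inequality for products of solutions

Let $X=V\times V$, with points $(\rho_1,\rho_2)$, $\rho_j=\alpha_j+i\gamma_j$. Put $e=e_n$ and define
$$k=\rho_1+\rho_2,\qquad \sigma=\operatorname{Re}k=\sigma'+\tau e\quad(\sigma'\perp e),$$
$$R=(|\alpha_1|^2+|\alpha_2|^2)^{1/2},\qquad r=\min_j|\alpha_j|,\qquad s=\frac\tau R,\qquad \Theta=\frac{r^b|k|}{R}.$$
Note that $2R^2=|\rho_1|^2+|\rho_2|^2$ and $R\le2r+|\sigma|$. When $\tau\ge1$ and $|\sigma'|\le1$, it follows that
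$$\tau\le|k|\le2R,\qquad s\le\sqrt2,\qquad R\ge6\tau\ \Longrightarrow\ r\ge R/3.\tag{7}$$

Call $v=(v_1,v_2)\in\mathbb C^{2n}$ *admissible* at $(\rho_1,\rho_2)$ if
$$v_1\cdot\rho_1=v_2\cdot\rho_2=0,\qquad v_1+v_2\in\mathbb Ce .$$
Such vectors are tangent to $X$ and annihilate functions of $\sigma'$. For smooth $g$ on $X$ put
$$\mathcal Dg=r\,\sup\{|\bar\partial_vg|:v\text{ admissible},\ |v|\le1\}.$$

Let $\|Q_1\|_p,\|Q_2\|_p\le\varepsilon$ with $\varepsilon$ small, and let $u^{(j)}_\rho$ be the corresponding solutions. For $f\in L^p$ supported in $\{|x|\le1\}$, define
$$F(\rho_1,\rho_2)=\int f\,u^{(1)}_{\rho_1}u^{(2)}_{\rho_2}\,dx,\qquad \hat f(k)=\int f\,e^{k\cdot x}\,dx .$$
The function $F$ is smooth on $X$, and (5) gives
$$|F|\le C_fe^{|\sigma|},\qquad |F-\hat f(k)|\le C_fe^{|\sigma|}(1+r)^{-\vartheta}.\tag{8}$$

**Lemma 7.** For fixed $(\alpha_1,\alpha_2)$ with $\tau\ge1$ and $|\sigma'|\le1$,
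$$\int_{S_{\alpha_1}\times S_{\alpha_2}}\frac\tau{|k|}(\mathcal DF)^2\le C\varepsilon^2\int_{S_{\alpha_1}\times S_{\alpha_2}}\Theta|F|^2,\qquad C=C(n,p).$$

*Proof.* Let $T_j$ be the operator of Lemma 6 for $Q_j$, acting in $\gamma_j$. Norms below are in $L^2(S_{\alpha_1}\times S_{\alpha_2})$. By (6),
$$\mathcal DF\le Cr\sum_j|\alpha_j|^{-2}\,\big|T_j(\bar kF)-\bar k\,T_jF\big| .$$

Suppose $R\le6\tau$, so that $\Theta\ge r^b/6$. The $j$th commutator is unchanged if $\bar k$ is replaced by $\bar\rho_j$. Hence
$$\|\mathcal DF\|\le C\varepsilon\sum_jr|\alpha_j|^{b/2-1}\|F\|\le C\varepsilon r^{b/2}\|F\|.$$

Suppose $R>6\tau$. Then $r,|\alpha_1|,|\alpha_2|$ are comparable to $R$. Estimating the two terms of each commutator separately and using $\tau\le|k|\le2R$, we get
$$\big\|(\tau/|k|)^{1/2}\mathcal DF\big\|\le C\varepsilon R^{b/2-1}\big(\|kF\|+(\tau R)^{1/2}\|F\|\big)\le C\varepsilon R^{(b-1)/2}\big\||k|^{1/2}F\big\| .$$
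This proves the claim in both cases. ∎

We may multiply this inequality by any nonnegative function of $(\alpha_1,\alpha_2)$, however rapidly that function varies.

## 4. A Carleman estimate in the complex frequencies

Give $V$ the measure $|\alpha|^{-2}\,dS_\alpha(\gamma)\,d\alpha$, and give $X$ the product measure $\mu$. Up to a constant, the measure on $V$ is $\delta(\operatorname{Re}\rho\cdot\rho)\,\delta(\operatorname{Im}\rho\cdot\rho)\,d\alpha\,d\gamma$. In the chart obtained by eliminating a nonzero coordinate $\rho_l$, its density is a constant times $|\rho_l|^{-2}$. Thus the density of $\mu$ is locally the squared modulus of a nonvanishing holomorphic function.

Put $W=\tau\log(R/\sqrt\tau)$.

**Proposition 8.** There are constants $\tau_0\ge2$ and $\kappa_0,C>0$, and a smooth real function $w_0(\alpha_1,\alpha_2)$ on $X\cap\{\tau>0\}$, all depending only on $n,p$, with the following properties. First,
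$$0.88\,\tau\le w_0\le0.92\,\tau\qquad\text{for }\tau\ge\tau_0 .$$
Second, if $0<\kappa\le\kappa_0$ and $w=w_0+\kappa W$, then
$$\int\Theta|g|^2e^{-2w}\,d\mu\le C\int\frac\tau{|k|}(\mathcal Dg)^2e^{-2w}\,d\mu\tag{9}$$
for all $g\in C_c^\infty(X)$ supported in $X_0=\{\tau\ge\tau_0,\ |\sigma'|\le1,\ s\le7/5\}$.

*Proof.* Fix a smooth $\omega:\mathbb R\to[0,1]$ equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. Put $\tilde\omega=1-\omega$.

**Step 1: reduction to pointwise inequalities.** Let $Z$ be a holomorphic vector field on an open subset of $X$. By the form of $\mu$, the formal adjoint of $\bar Z$ is $-Z-h$ with $h$ holomorphic. Since $[Z,\bar Z]=0$ and $\bar Zh=0$, the operator $\mathcal P=\bar Z+\bar Zw$ satisfies $[\mathcal P^*,\mathcal P]=-2Z\bar Zw$. Applying this to $e^{-w}g$, with $g$ compactly supported in the domain of $Z$, gives
$$-2\int(Z\bar Zw)|g|^2e^{-2w}\,d\mu\le\int|\bar Zg|^2e^{-2w}\,d\mu.\tag{10}$$

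We shall construct finitely many pairs $(Z,\chi)$. In each pair $\chi$ is smooth and real, and $Z$ is holomorphic near $X_0\cap\operatorname{supp}\chi$ with admissible coefficient vector $v$. On $X_0$ they will satisfy
$$\chi^2|v|^2\le Cr^2\tau/|k|,\qquad |Z\chi|^2\le C\tau^{-b}\Theta,\tag{11}$$
$$-\sum_{(Z,\chi)}\chi^2\,Z\bar Zw\ge c\,\Theta.\tag{12}$$
Given these, apply (10) to each $\chi g$ and sum. For large $\tau_0$ the terms containing $Z\chi$ are absorbed, and (9) follows.

**Step 2: the weight.** Put $P_t=\tau s^t$ for $t>0$, and
$$P=P_{1-b}+(2/s_0)^NP_N,\qquad Y=\sum_j|\alpha_j|^b\,\omega(|\alpha_j|/\tau),$$
$$w_0=0.9\,\tau+\tau^b-Y-c_*P .$$
We choose a constant $A$ in Step 3, then $s_0$ in Step 4, then $N\ge1$ in Step 5. Next we choose $c_*>0$ so that $c_*P\le\tau/100$, which is possible because $s\le\sqrt2$. Finally we choose $\kappa_0$ small and $\tau_0$ large.

Since $Y=O(\tau^b)$, the stated bounds on $w_0$ hold. By (7), $Y=0$ on $X_0\cap\{R>6\tau\}$.

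For a holomorphic field $Z$ with coefficient vector $v$, write
$$\phi=Z\log\tau,\qquad\psi=Z\log R,\qquad\ell=Z\bar Z\log R,\qquad J=2\operatorname{Re}(\bar\phi\psi)+\ell .$$
Explicitly,
$$\phi=\frac{(v_1+v_2)\cdot e}{2\tau},\qquad\psi=\frac{\bar\rho_1\cdot v_1+\bar\rho_2\cdot v_2}{4R^2},\qquad\ell=\frac{\operatorname{dist}\big(v,\mathbb C(\rho_1,\rho_2)\big)^2}{4R^2}.\tag{13}$$
Since $Z\bar Z\tau=0$, differentiation gives
$$\begin{aligned}Z\bar ZP_t&=tP_t\big(t|\phi-\psi|^2+|\phi|^2-J\big),\\ Z\bar ZW&=\tau\big(J-\tfrac12|\phi|^2\big),\\ Z\bar Z\tau^b&=-b(1-b)\tau^b|\phi|^2 .\end{aligned}\tag{14}$$

**Step 3: the region $|k|\ge A\tau$.** Take $A\ge13$. Then $R>6\tau$, and $|k\cdot k|\ge|k|^2-2|\sigma|^2\ge|k|^2/2$. Use the field
$$v_j=\frac e2+\frac{k_n\rho_j-\rho_{j,n}k}{k\cdot k},\qquad j=1,2 .$$
It is admissible because $k\cdot\rho_j=k\cdot k/2$ and $v_1+v_2=e$. With constants independent of $A$,
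$$|v|\le CR/|k|,\qquad\phi=1/(2\tau),\qquad|\psi|\le C/|k|,\qquad\ell\le C/|k|^2 .$$
Fix $A$ so large that $J\le|\phi|^2/2$. By (14), $Z\bar ZP_t\ge0$ for all $t>0$, and $Z\bar ZW\le0$. Hence $-Z\bar Zw\ge c\tau^{b-2}$. Take
$$\chi=\tilde\omega\big(|k|/(A\tau)\big)\,\big(\tau^{2-b}|k|R^{b-1}\big)^{1/2}.$$
In this region $\Theta$ is comparable to $|k|R^{b-1}$, and the derivatives of $\log\tau$, $\log|k|$ and $\log R$ along $Z$ are $O(1/\tau)$. Also $\chi^2|v|^2\le Cs^{1-b}R^2\tau/|k|$. These facts give (11).

The contribution of this pair to (12) is nonnegative, and it is at least $c\Theta$ where $|k|\ge2A\tau$.

**Step 4: the region $|k|\le4A\tau$, $s\le2s_0$.** Take $s_0<1/12$. Then $R>6\tau$, and $\Theta$ is comparable to $\tau^bs^{1-b}$. For $1\le l<n$ put
$$M_l=\rho_{1,l}\rho_{2,n}-\rho_{1,n}\rho_{2,l}=k_l\rho_{2,n}-k_n\rho_{2,l},\qquad d_l=\frac{|M_l|}{R\tau},\qquad d_0=\frac{|\rho_{2,n}|}R .$$
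Since $|k_n|\ge\tau$, we have $|\rho_{2,l}|/R\le d_l+4Ad_0$. As $|\rho_2|\ge R/3$, there is $c_0=c_0(n,A)>0$ with $\max_{0\le l<n}d_l\ge2c_0$.

Define admissible fields by
$$Z_0:\quad v_1=\rho_1,\qquad v_2=-\rho_1+\frac{\rho_1\cdot\rho_2}{\rho_{2,n}}\,e,$$
$$Z_l:\quad v_1=-v_2=\rho_1-\frac{\rho_1\cdot\rho_2}{M_l}\,(\rho_{1,l}e-\rho_{1,n}e_l)\qquad(1\le l<n).$$
We use $Z_l$ where $d_l\ge c_0$. Since $\rho_1\cdot\rho_2=k\cdot k/2=O(\tau^2)$, each field satisfies there
$$v=(\rho_1,\rho_2)+O(\tau),\qquad v_1+v_2=O(s\tau),$$
with constants depending only on $n,A$. Thus $\phi=O(s)$, $\psi=\frac12+O(s)$, $\ell=O(s^2)$ and $J=O(s)$.

Fix $s_0$ so small that $|\phi-\psi|\ge1/4$ and $|J|\le(1-b)/32$. By (14), $Z_l\bar Z_lP_t\ge t^2P_t/32$ for every $t\ge1-b$. For small $\kappa_0$ it follows that
$$-Z_l\bar Z_lw\ge c\,c_*\tau s^{1-b}-C\kappa\tau s\ge c'\Theta .$$

Take
$$\chi_l=\omega\big(|k|/(2A\tau)\big)\,\omega(s/s_0)\,\tilde\omega(d_l/c_0).$$
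On the respective supports we have $Z_0\rho_{2,n}=\rho_{2,n}(1+O(s))$ and $Z_lM_l=M_l+O(\tau^2)=M_l(1+O(s))$. Since $\psi=\frac12+O(s)$ and $\phi=O(s)$, this gives $Z_l\log d_l=O(s)$ for all $0\le l<n$. Also $Z_l\log(|k|/\tau)=O(s)$. The derivative of $\omega(s/s_0)$ is bounded and supported in $\{s\ge s_0\}$. Therefore $|Z_l\chi_l|\le Cs$. Together with $|v|\le Cr$, this gives (11).

The contribution of these pairs to (12) is nonnegative, and it is at least $c\Theta$ where $|k|\le2A\tau$ and $s\le s_0$.

**Step 5: the region $s\ge s_0/2$.** At every point, $|\rho_{1,n}|\ge\tau/2$ or $|\rho_{2,n}|\ge\tau/2$. We use the following pairs, together with those obtained by exchanging the indices $1$ and $2$.

Take the cutoff
$$\chi=\tilde\omega(2s/s_0)\,\tilde\omega(4|\rho_{1,n}|/\tau)$$
with each of the admissible fields $Z_{il}$, $1\le i<l\le n$, given by
$$v_2=\rho_{2,i}e_l-\rho_{2,l}e_i,\qquad v_1=-v_2+\frac{\rho_1\cdot v_2}{\rho_{1,n}}\,e.\tag{15}$$
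On $X_0\cap\operatorname{supp}\chi$, the quantities $R,|k|,|\alpha_1|$ are comparable to $\tau$. Hence $|\alpha_2|$ is comparable to $r$, and $\Theta$ to $r^b$. We have $|v|\le Cr$ and $|Z_{il}\chi|\le Cr/\tau$, which gives (11). Also $|J|\le C(r/\tau)^2$.

We prove in Step 6 that, for large $\tau$,
$$\sum_{i<l}|\phi-\psi|^2\ge c(r/\tau)^2\qquad\text{on }X_0\cap\operatorname{supp}\chi.\tag{16}$$
Here $(2/s_0)^NP_N\ge\tau$. By (14) and (16), we can therefore fix $N$ so large that
$$\sum_{i<l}Z_{il}\bar Z_{il}P\ge\tau(r/\tau)^2 .$$

Next consider $Y$, writing $|\alpha_j|=|\rho_j|/\sqrt2$. On the present set, $Y-|\alpha_2|^b$ is homogeneous of degree $b$ and extends smoothly across $\rho_2=0$. So $Z_{il}\bar Z_{il}(Y-|\alpha_2|^b)=O(\tau^{b-2}r^2)$. Moreover,
$$Z_{il}\bar Z_{il}|\rho_2|^b\ge\tfrac{b^2}4|\rho_2|^{b-2}|v_2|^2,\qquad\sum_{i<l}|v_2|^2=(n-1)|\rho_2|^2 .$$
Consequently, for small $\kappa_0$ and large $\tau_0$,
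$$-\sum_{i<l}Z_{il}\bar Z_{il}w\ge cr^b+(c_*\tau-C\tau^b-C\kappa\tau)(r/\tau)^2\ge c'\Theta .$$
The total contribution of these pairs to (12) is nonnegative, and it is at least $c\Theta$ where $s\ge s_0$.

The three sets on which we have obtained the lower bound $c\Theta$ cover $X_0$. This proves (12), subject to (16).

**Step 6: proof of (16).** Suppose it fails for every $c>0$ and every lower threshold for $\tau$. Then there is a sequence with $\tau\to\infty$ along which $(\tau/|\rho_2|)^2\sum|\phi-\psi|^2\to0$.

Divide $(\rho_1,\rho_2)$ by $\tau$ and pass to a subsequence. We obtain a limit $(\rho_1,\rho_2)$ with $\sigma=e$, $s\le7/5$ and $|\rho_{1,n}|\ge1/4$. We may also assume that the directions $\rho_2/|\rho_2|$ converge to some $\zeta\in V$.

The vectors $\zeta_ie_l-\zeta_le_i$ span $\{v_2:v_2\cdot\zeta=0\}$. By (13), the linear form
$$\Phi(v)=\tfrac12(v_1+v_2)\cdot e-\frac{\bar\rho_1\cdot v_1+\bar\rho_2\cdot v_2}{4R^2}$$
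therefore vanishes whenever $v_2\cdot\zeta=0$ and $v_1$ is given by the second formula in (15).

If $\rho_2=0$, then $R=1$ and $\bar\rho_1=2e-\rho_1$, so $\Phi(v)=v_2\cdot e/2$. This forces $e\in\mathbb C\zeta$, which is impossible since $e\cdot e=1$.

If $\rho_2\ne0$, then $\Phi$ vanishes on all admissible vectors. It is thus a linear combination of the forms that define admissibility. So there are $c_1,c_2\in\mathbb C$ and $\xi\in\mathbb C^n$ with
$$\xi=\bar\rho_1-c_1\rho_1=\bar\rho_2-c_2\rho_2,\qquad\xi_n=2R^2 .$$
Let $\Pi_j=\operatorname{span}_{\mathbb R}(\alpha_j,\gamma_j)$. Its complexification has basis $\rho_j,\bar\rho_j$, and the only null vectors in it are multiples of these two. There are three cases.

- If $\Pi_1\ne\Pi_2$, then $\xi$ is a complex multiple of a real vector. It is real because $\xi_n>0$. Hence $c_1=c_2=-1$ and $\alpha_1=\alpha_2$.
- If $\rho_2=t\rho_1$, comparing the coefficients of $\bar\rho_1$ gives $t=1$. Again $\alpha_1=\alpha_2$.
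- If $\rho_2=t\bar\rho_1$, then $\xi-\bar k\in\mathbb C\rho_1\cap\mathbb C\bar\rho_1=\{0\}$. Hence $2R^2=\operatorname{Re}k_n=1$.

In each case $s=\sqrt2>7/5$, a contradiction. ∎

## 5. A support theorem

**Theorem 9.** There are $\varepsilon,\delta>0$, depending only on $n,p$, with the following property. If $Q_j,f,F$ are as in Section 3 and
$$|F|\le Ce^{\sqrt5R/2}\quad\text{on }X\tag{17}$$
for some constant $C$, then $f=0$ for $|x|>1-\delta$.

*Proof.* **Step 1: a weighted bound for $F$.** Let $\tau_1\ge\tau_0$ be large and put $\kappa=4n/\tau_1$. Constants below are independent of $\tau_1$ unless indicated.

Choose a smooth $\chi_*$ with values in $[0,1]$, equal to $1$ for $s\le4/3$ and to $0$ for $s\ge7/5$. Put
$$\chi=\tilde\omega(\tau/\tau_1)\,\omega(2|\sigma'|)\,\chi_*(s),\qquad\theta_\nu=\omega(R/\nu)\,\tilde\omega(\nu|\alpha_1|)\,\tilde\omega(\nu|\alpha_2|).$$
Apply (9) to $g=\chi\theta_\nu F$. The cutoffs and the weight depend only on $(\alpha_1,\alpha_2)$. By Lemma 7, the term containing $\mathcal DF$ is therefore absorbed if $\varepsilon=\varepsilon(n,p)$ is small. We obtain
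$$\int\Theta\,\chi^2\theta_\nu^2|F|^2e^{-2w}\,d\mu\le C\int\big(\mathcal D(\chi\theta_\nu)\big)^2|F|^2e^{-2w}\,d\mu.\tag{18}$$

On $\operatorname{supp}\chi$ we have $\kappa\tau\ge4n$ and $\sqrt\tau/R\le\sqrt{2/\tau}\le1$. Hence
$$e^{-\kappa W}=(\sqrt\tau/R)^{\kappa\tau}\le CR^{-2n}(2/\tau)^{(\kappa\tau-4n)/2}\le CR^{-2n}.\tag{19}$$
The measure $\mu$ is finite on bounded sets and homogeneous of degree $4n-8$, so $\int_{R\ge1}R^{2-4n}d\mu<\infty$. By (8) and the first inequality in (19), $|F|e^{-w}\le C(\tau_1)R^{-2n}$ on $\operatorname{supp}\chi$. The functions $\mathcal D\theta_\nu$ are uniformly bounded and tend to zero pointwise, and $\mathcal D\chi\le CR$. Dominated convergence and Fatou's lemma now let us replace $\theta_\nu$ by $1$ in (18).

Admissible vectors annihilate the cutoff in $\sigma'$. So $\mathcal D\chi$ vanishes unless $\tau\le2\tau_1$ or $s\ge4/3$.

- Where $\tau\le2\tau_1$, (8) gives $|F|e^{-w_0}\le Ce^{0.24\tau_1}$.
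- Where $s\ge4/3$, (17) gives $|F|\le Ce^{0.84\tau}$, so $|F|e^{-w_0}\le C$.

With (19), we conclude that
$$\int\Theta\,\chi^2|F|^2e^{-2w}\,d\mu\le Ce^{\tau_1/2}.\tag{20}$$

**Step 2: a bound for $\hat f$.** Fix a real $\xi'\perp e$; constants may now depend on it. Put
$$\tau_2=50\tau_1,\qquad k_0=\tau_2e+i\xi',\qquad R_0=e^{\tau_1/(400n)},$$
so that $\kappa\log R_0=1/100$.

For large $\tau_1$ there is a point of $X$ with $k=k_0$ and $R=R_0$. To see this, choose a real unit vector $e'$ orthogonal to $e$ and $\xi'$. Since $k_0\cdot k_0\ne0$ and $n\ge3$, there is $e''\in\mathbb C^n$ with $e''\cdot e''=1$ and $e''\cdot k_0=e''\cdot e'=0$. The vectors
$$\rho_{1,2}=\tfrac12k_0\pm\tfrac i2\sqrt{k_0\cdot k_0}\,(e'\cos z+e''\sin z),\qquad z\in\mathbb C,$$
are null. They have $R=O(\tau_2)$ at $z=0$, and $R\to\infty$ as $\operatorname{Im}z\to\infty$. So $R=R_0$ for some $z$, and both vectors are then nonzero.

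Let $\mathcal B$ be the set of points of $X$ within distance $1/R_0$ of this point. The coordinate description of $\mu$ gives $\mu(\mathcal B)\ge cR_0^{-4n}$. For large $\tau_1$ we have on $\mathcal B$
$$\chi=1,\qquad r\ge cR_0,\qquad\Theta\ge c/R_0,\qquad w\le0.93\,\tau_2+1 .$$
By (20), some point of $\mathcal B$ satisfies
$$|F|\le CR_0^{2n+1/2}e^{\tau_1/4}e^{0.93\tau_2}\le Ce^{0.94\tau_2}.$$
At this point $|k-k_0|\le2/R_0$, so $|\hat f(k)-\hat f(k_0)|\le Ce^{\tau_2}/R_0$. Using (8), we obtain
$$|\hat f(\tau_2e+i\xi')|\le Ce^{0.94\tau_2}+Ce^{\tau_2}R_0^{-\vartheta}\le Ce^{(1-\delta)\tau_2},\qquad\delta=\frac{\vartheta}{20000\,n},\tag{21}$$
for all large real $\tau_2$.

**Step 3: the support.** The entire function
$$h(z)=\int_{x_n>1-\delta}f(x)\,e^{i\xi'\cdot x}\,e^{z(x_n-1+\delta)}\,dx$$
has exponential type and is bounded for $\operatorname{Re}z\le0$. By (21) it is also bounded on the positive real axis. The Phragmén–Lindelöf principle in the two remaining quadrants shows that $h$ is bounded, hence constant. It tends to zero as $z\to-\infty$, so $h=0$.

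Since $\xi'$ was arbitrary, Fourier uniqueness gives $f=0$ for $x_n>1-\delta$. The hypotheses are invariant under rotations, so $f=0$ for $|x|>1-\delta$. ∎

## 6. Proof of Theorem 4

We may take $U$ to be a ball. For $u\in C_c^\infty(U)$ we have $G_2L_1u=G_1L_1u=u$ on $U$. Applying $L_2$ gives $L_1u=L_2u$, so $q_1=q_2$ on $U$.

Consider the largest open subset of $D$ on which $q_1=q_2$ almost everywhere, and let $D_0$ be its component containing $U$. For any source $\varphi$, the function $(G_1-G_2)\varphi$ solves the homogeneous equation in $D_0$. If $\varphi$ is supported in $U$, it vanishes in $D_0$ by unique continuation. By symmetry, $(G_1-G_2)\varphi$ then vanishes in $U$ for every $\varphi$ supported in $D_0$. A second use of unique continuation gives
$$G_1\varphi=G_2\varphi\ \text{ on }D_0\qquad\text{for all }\varphi\in H^{-1}_{\rm comp}(D_0).\tag{22}$$
It remains to show that $D_0=D$.

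Suppose not. Choose $x_0\in D_0$ close to a point of $D\cap\partial D_0$, and put $d=\operatorname{dist}(x_0,\partial D_0)$. Under $x=x_0+dy$, the potentials become $d^2q_j(x_0+dy)$, whose $L^p(|y|<6)$ norms are $O(d^{2-n/p})$. We may therefore assume that
$$0\in D_0,\qquad\operatorname{dist}(0,\partial D_0)=1,\qquad\{|y|\le6\}\subset D,$$
and that $\|q_j\|_{L^p(|y|<6)}$ is as small as we wish.

Write $x^*=x/|x|^2$. Put $Q_j(x)=|x|^{-4}q_j(x^*)$ for $1/6<|x|<4$, and $Q_j=0$ elsewhere. We arrange that $\|Q_j\|_p\le\varepsilon$, with $\varepsilon$ from Theorem 9. For $(\rho_1,\rho_2)\in X$, the Kelvin transforms
$$u_j(y)=|y|^{2-n}u^{(j)}_{\rho_j}(y^*)$$
solve $L_ju_j=0$ in $1/4<|y|<6$. By (5), and by interior estimates on $2<|y|<6$,
$$\|u_j\|_{L^m(1<|y|<6)}\le Ce^{|\alpha_j|},\qquad\|u_j\|_{H^1(3<|y|<5)}\le Ce^{|\alpha_j|/2}.\tag{23}$$

Choose $\eta\in C_c^\infty(1/3<|y|<5)$ equal to $1$ on $1/2\le|y|\le4$. Then $L_j(\eta u_j)=\varphi_j+\psi_j$, where $\varphi_j$ is supported in $\{|y|\le1/2\}\subset D_0$ and $\psi_j$ is supported in $\{4\le|y|\le5\}$. By (23), $\|\psi_j\|_{L^2}\le Ce^{|\alpha_j|/2}$. Therefore
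$$z_j:=G_j\varphi_j=\eta u_j-G_j\psi_j,\qquad\|G_j\psi_j\|_{H^1(|y|<4)}\le Ce^{|\alpha_j|/2}.\tag{24}$$

Choose $\chi\in C_c^\infty(|y|<4)$ equal to $1$ on $|y|\le3$. By (22) and symmetry, $\langle\varphi_1,z_2\rangle=\langle\varphi_2,z_1\rangle$. Hence
$$\begin{aligned}0&=\langle L_1z_1,\chi z_2\rangle-\langle L_2z_2,\chi z_1\rangle\\&=\int\chi(q_1-q_2)z_1z_2\,dy+\int\nabla\chi\cdot(z_2\nabla z_1-z_1\nabla z_2)\,dy .\end{aligned}$$
By (23) and (24), the last integral is $O(e^{(|\alpha_1|+|\alpha_2|)/2})$. The first is taken over $1\le|y|\le4$, where $z_j=u_j-G_j\psi_j$. Expand the product and use Hölder's inequality and $H^1\subset L^m$. This gives
$$\Big|\int\chi(q_1-q_2)u_1u_2\,dy\Big|\le C\big(e^{|\alpha_1|+|\alpha_2|/2}+e^{|\alpha_1|/2+|\alpha_2|}\big)\le Ce^{\sqrt5R/2}.$$

After the substitution $y=x^*$, the integral on the left is $F(\rho_1,\rho_2)$ for
$$f(x)=\chi(x^*)\,(Q_1-Q_2)(x),$$
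which is supported in $1/4\le|x|\le1$. By Theorem 9, $f$ vanishes near the unit sphere. So $q_1=q_2$ on a ball about $0$ of radius greater than $1$. This contradicts $\operatorname{dist}(0,\partial D_0)=1$. ∎

## 7. Boundary measurements

### Proof of Theorem 1

Add a small bump to a Lipschitz graph representing part of $\Gamma$. This gives a Lipschitz domain $\tilde\Omega\supset\Omega$ such that $U=\tilde\Omega\setminus\overline\Omega$ is nonempty and connected, and $\overline U\cap\partial\Omega\subset\Gamma$. Extend $q_j$ by zero.

Let $H=H^1_0(\tilde\Omega)$ for the data $\mathcal C^D_\Gamma$, and $H=H^1(\tilde\Omega)$ for the data $\mathcal C^N_\Gamma$. Define $\mathcal A_j:H\to H^*$ by
$$\langle\mathcal A_ju,h\rangle=\int_{\tilde\Omega}(\nabla u\cdot\nabla h+q_juh)\,dx .$$
These operators are symmetric and Fredholm of index zero.

*Transfer property.* If $\mathcal A_1u=\varphi\in H^{-1}_{\rm comp}(U)$, there is $u'\in H$ with $\mathcal A_2u'=\varphi$ and $u'=u$ on $U$. The same holds with the indices exchanged.

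Indeed, $u|_\Omega$ is a solution for $q_1$. Its trace (in the Dirichlet case) or its normal derivative (in the Neumann case) is supported in $\overline U\cap\partial\Omega$. Replace it in $\Omega$ by a solution for $q_2$ with the same local data. The traces match on $\Gamma$, so the resulting function $u'$ lies in $H$. For $h\in H$,
$$\langle\mathcal A_2u'-\mathcal A_1u,h\rangle=\big\langle\partial_\nu(u'|_\Omega)-\partial_\nu(u|_\Omega),\,h|_{\partial\Omega}\big\rangle .$$
In the Dirichlet case this vanishes because $h|_{\partial\Omega}$ is supported in $\Gamma$. In the Neumann case the two normal derivatives agree on all of $\partial\Omega$.

We now remove possible kernels. Fix a ball $U'\Subset U$. By unique continuation, restriction to $U'$ is injective on $\ker\mathcal A_1$. So there are $\theta_1,\dots,\theta_d\in C_c^\infty(U')$ such that $u\mapsto(\int u\theta_i)_i$ is an isomorphism from $\ker\mathcal A_1$ to $\mathbb C^d$. Put $\mathcal Su=\sum_i(\int u\theta_i)\theta_i$.

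If $(\mathcal A_1+\mathcal S)u=0$, pairing with $\ker\mathcal A_1$ gives $\int u\theta_i=0$ for all $i$. Then $u\in\ker\mathcal A_1$, and so $u=0$. If $(\mathcal A_2+\mathcal S)u=0$, the transfer property gives an element of $\ker(\mathcal A_1+\mathcal S)$ equal to $u$ on $U$. Thus $u=0$ on $U$, and $u=0$ by unique continuation.

Hence $G_j=(\mathcal A_j+\mathcal S)^{-1}$ exists. It restricts to a Green operator for $L_j$ on the domain $\tilde\Omega\setminus\overline{U'}$. For $\varphi$ compactly supported in $U\setminus\overline{U'}$, apply the transfer property to $u=G_1\varphi$, whose source is $\varphi-\mathcal Su$. It gives $G_1\varphi=G_2\varphi$ on $U$. Theorem 4 now yields $q_1=q_2$. ∎

### Proof of Corollary 2

Repeat the construction with $\tilde\Omega_j=\tilde\Omega\setminus\overline{O_j}$ and the spaces $H^1_0(\tilde\Omega_j)$. The transfer property is unchanged, because the matching across $\Gamma$ involves only test functions supported near $\overline U$. We obtain Green operators $G_j$ on $D_j=\tilde\Omega_j\setminus\overline{U'}$ which agree on $U\setminus\overline{U'}$.

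Let $D'$ be the component of $\tilde\Omega_1\cap\tilde\Omega_2$ containing $U$. By Theorem 4, $q_1=q_2$ and $G_1=G_2$ on $D'\setminus\overline{U'}$. By symmetry it suffices to show that $D'=\tilde\Omega_2$.

Otherwise there is $x_0\in\tilde\Omega_2\cap\partial D'$, and necessarily $x_0\in\partial\tilde\Omega_1$. Since $p>n/2$, solutions with $L^p$ sources are continuous in the interior, and also up to a Lipschitz boundary on which their trace vanishes. Approaching $x_0$ from $D'$, we find
$$(G_2\varphi)(x_0)=0\qquad\text{for all }\varphi\in C_c^\infty(U\setminus\overline{U'}).$$

By the local boundedness estimate, the functional $\varphi\mapsto(G_2\varphi)(x_0)$ is bounded on $L^p(D_2)$. It is also bounded in the $H^{-1}$ norm on sources supported in any fixed compact subset of $D_2\setminus\{x_0\}$. It is therefore represented by a function
$$g\in L^{p'}(D_2)\cap H^1_{\rm loc}(D_2\setminus\{x_0\}).$$
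The identity $G_2L_2h=h$ gives $L_2g=\delta_{x_0}$. But $g$ vanishes on $U\setminus\overline{U'}$, so $g=0$ almost everywhere by unique continuation. This is a contradiction. ∎

### Proof of Corollary 3

By boundary determination, $a_1=a_2$ on $\Gamma$. Put
$$q_j=\frac{\Delta\sqrt{a_j}}{\sqrt{a_j}}\in L^p(\Omega),\qquad\beta_j=\partial_\nu\log\sqrt{a_j}\in L^p(\partial\Omega).$$
The substitution $z=\sqrt{a_j}\,u$ shows that the Dirichlet problem for $L_j=-\Delta+q_j$ is uniquely solvable. It also shows that the Dirichlet-to-Neumann maps satisfy $\Lambda_{q_j}=a_j^{-1/2}\Lambda_{a_j}a_j^{-1/2}+\beta_j$. Thus, if $L_jz_j=0$ and the traces $g_j$ of $z_j$ are supported in $\Gamma$, Green's formula gives
$$\int_\Gamma(\beta_1-\beta_2)g_1g_2\,dS=\int_\Omega(q_1-q_2)z_1z_2\,dx.\tag{25}$$

In a boundary chart inside $\Gamma$ with first coordinate $t$, take $g_1=\varphi_1e^{i\lambda t}$ and $g_2=\varphi_2e^{-i\lambda t}$, where $\varphi_j\in C_c^1$. Their harmonic extensions $h_j$ are uniformly bounded. By the Poisson formula and the Riemann–Lebesgue lemma, they tend to zero pointwise as $\lambda\to\infty$, hence also in $L^m(\Omega)$. Therefore $z_j=h_j-L_j^{-1}(q_jh_j)\to0$ in $L^m(\Omega)$, where $L_j^{-1}$ is the Dirichlet inverse.

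The left side of (25) is independent of $\lambda$, so $\beta_1=\beta_2$ on $\Gamma$. It follows that $\mathcal C^D_\Gamma(q_1)=\mathcal C^D_\Gamma(q_2)$, and Theorem 1 gives $q_1=q_2$.

Finally, $\sqrt{a_1}-\sqrt{a_2}$ solves $L_1z=0$ and has zero Cauchy data on $\Gamma$. Extending it by zero across $\Gamma$ and applying unique continuation gives $a_1=a_2$. ∎
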